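\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\def\fd{\mathfrak{d}}
\def\rb{\mathrm{b}}
\def\db{\bar{\partial}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Elliptic One-Component Plasmas for $0<\beta\le 2$:\\
Infinite Point Processes and the\\ Gaussian Free Field Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
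Katori attached a doubly periodic determinantal point process to each of the seven families of irreducible reduced affine root systems. Each is the case $\beta=2$ of a neutral one-component plasma on a flat surface $X$, which is a torus for type $A$ and the quotient of a torus by $z\mapsto -z$ for the other six types. We study these plasmas for all $0<\beta\le2$ and all moduli $\tau$. We prove that the $N$-particle partition function equals $(\beta\det'\Delta_X/|X|)^{1/2}e^{-Nf(\beta)}$, times a local constant for each cone point of $X$, with relative error $O(e^{-c\sqrt N})$. For the torus the prefactor is $\sqrt{\beta\Im\tau}\,|\eta(\tau)|^2$. This establishes, for these surfaces and temperatures, the Gaussian free field correction predicted by Jancovici, Manificat and Pisani. We also prove that, seen from the origin, the seven types converge at the same rate to three infinite point processes.
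\end{abstract}

\section{Introduction}

In \cite{Kat19}, Katori used the Macdonald denominator formulas of Rosengren and Schlosser \cite{RS06} to construct determinantal point processes with doubly periodic weights $Q^{R_N}$, for $R_N=A_{N-1}$, $B_N$, $B_N^\vee$, $C_N$, $C_N^\vee$, $BC_N$, $D_N$. He evaluated their normalizations and showed that they degenerate to three Ginibre-like processes. He realized three of the seven as one-component plasmas at inverse temperature $\beta=2$, type $A$ being the model of Forrester \cite{For06}. Their free energies contain Dedekind's function $\eta(\tau)$, which he compared with the partition function of the Gaussian free field (GFF).

These results depend on determinants, but the GFF term is expected to be present throughout the fluid phase. Jancovici, Manificat and Pisani \cite{JMP94} predicted that a two-dimensional Coulomb system has the finite-size correction of the GFF with the opposite sign. See \cite{For06} for the torus, \cite{ZW06} for planar droplets, and \cite{JT00} for a physical derivation on the sphere from sum rules.

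In the present paper we prove this prediction for all seven types and all $0<\beta\le2$. Let $X$ be a torus $T$ of modulus $\tau$ for type $A$, and $T/\{\pm1\}$ otherwise, scaled so that the background density is one. Our main result, Theorem \ref{thm:main}, is
\begin{equation}\label{eq:intro}
\cZ_N(\beta)=\left(\frac{\beta\det'\Delta_X}{|X|}\right)^{1/2}e^{-Nf(\beta)}\prod_{a}\gamma_{n_a}(\beta)\,\Big(1+O(e^{-c\sqrt N})\Big).
\end{equation}
The product runs over the cone points of $X$, and $n_a\in\{0,1\}$ encodes the type. The functions $f,\gamma_0,\gamma_1$ depend on $\beta$ alone. For the torus, (\ref{eq:intro}) reads
\[
\log\cZ_N(\beta)=-Nf(\beta)+\tfrac12\log\beta+\log\big(\sqrt{\Im\tau}\,|\eta(\tau)|^2\big)+O(e^{-c\sqrt N}).
\]
For the other types there is a term $-\frac14\log N$ at every temperature in our range. Theorem \ref{thm:limit} extends the degeneration into three infinite processes to the same range, with an exponential rate.

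To our knowledge, the expansions available for $\beta\ne2$ stop at order $N$, at best with a power saving in the remainder \cite{LS17,BBNY19,AS21}. The constant term has been obtained at $\beta=2$; see \cite{For06,KMMW17,SY25,Bou25,BYY26} and the references there. The closest work for $\beta<2$ is that of Boursier and Lebl\'e \cite{BL26}. They prove, for $\beta\le2$, exponential decay of correlations, a uniqueness theorem for Gibbs states, and the existence of an infinite-volume limit. Their result suggested the range considered here. We know it only from its abstract, which does not announce a free energy expansion. We use nothing from it, and we claim no priority for the decay of correlations or for the existence of a bulk limit.

Our starting point is that $|z|^\beta=|z|^2e^{-(2-\beta)\log|z|}$ is the squared norm of a holomorphic section in a positively curved metric when $\beta\le2$. We combine H\"ormander's method \cite{Hor65} with the Helffer--Sj\"ostrand representation of covariances \cite{HS94} and the weights of Combes and Thomas \cite{CT73}. Complex-analytic methods have been applied to concentration and Poincar\'e inequalities for Coulomb gases in \cite{Ber19,Cha26,Ros26}. We also use Ward identities, as in \cite{AHM15,BBNY19}, and Kato's adiabatic transport \cite{Kato50}. For the constant term, systems of different sizes and shapes must be compared with an error $o(1/N)$. We do this by deformations which leave a large disc unchanged. In particular, we pass from $N+1$ particles to $N$ by trapping one particle at a distant attractive charge.

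The paper is organized as follows. Section 2 defines the models and recalls the case $\beta=2$. Section 3 proves the screening estimates. Section 4 constructs the infinite point processes. In Section 5 we compute the mean energy and integrate it in $\beta$ to obtain (\ref{eq:intro}). Section 6 lists what remains open. Two elementary estimates are placed in Appendices A and B.

\section{Preliminaries}

\subsection{Doubly periodic weights}

Let $\Lambda\subset\C$ be a lattice with shortest nonzero vector of length $\ell$, and let $T=\C/\Lambda$ have area $A$. Let $G$ be the mean-zero solution of $\Delta G=2\pi(A^{-1}-\delta_0)$ on $T$. If $\Lambda=L(\Z+\tau\Z)$ with $L>0$, then
\begin{equation}\label{eq:G}
G(z)=-\log\left|\frac{\vartheta_1(z/L;\tau)}{\eta(\tau)}\right|+\frac{\pi(\Im z)^2}{A}.
\end{equation}
For $|z|<\ell$ we have
\begin{equation}\label{eq:Gexp}
G(z)=-\log|z|+G_0+\frac{\pi|z|^2}{2A}+\Re w(z),\qquad
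e^{-G_0}=\frac{2\pi\fd}{\sqrt A},\qquad \fd=\sqrt{\Im\tau}\,|\eta(\tau)|^2,
\end{equation}
where $w$ is holomorphic and $w(0)=0$. There are two cases, labelled by $m$.

\begin{itemize}
\item $m=1$ (type $A$). Put $X=T$, $\cA=\emptyset$, $\cN=N$ and $K(x,y)=G(x-y)$. Let $\cR$ consist of the forms $z_i-z_j$, $i<j$.
\item $m=2$. Put $X=T/\{\pm1\}$ and $K(x,y)=G(x-y)+G(x+y)$. The four points of $\cA=\frac12\Lambda/\Lambda$ are the cone points, or \emph{corners}, of $X$. Choose $n_a\in\{0,1\}$ for $a\in\cA$, and put $\cN=2(N-1)+\sum_an_a$. Let $\cR$ consist of the forms $z_i\pm z_j$, $i<j$, and $z_i-a$ with $n_a=1$.
\end{itemize}
For $m=2$, functions on $X$ are identified with even functions on $T$. Define
\[
H=\sum_{\alpha\in\cR}G(\alpha(z))=\sum_{i<j}K(z_i,z_j)+\sum_i\sum_{a\in\cA}n_aG(z_i-a).
\]
Let $\bP$ be the probability measure on $X^N$ proportional to $e^{-\beta H}$, with expectation $\bE$. We take $A=\cN$ unless stated otherwise, and call such a model \emph{normalized}.

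By (\ref{eq:G}), the weight $Q^{R_N}$ of \cite{Kat19} is a constant times $e^{-2H}$ when the set $\{a:n_a=1\}$ is as follows:
\[
D:\emptyset,\quad B:\{0\},\quad B^\vee:\{0,\tfrac L2\},\quad C^\vee:\{0,\tfrac{L\tau}2\},\quad BC:\{0,\tfrac{L\tau}2,\tfrac{L+L\tau}2\},\quad C:\cA .
\]
The weight $Q^{A_{N-1}}$ has one more factor, a periodic function of $\sum_jz_j$; see Remark \ref{rem:com}.

Put $q_a=n_a-\frac12$ and interpret $G(0)$ as $G_0$. The total energy and the partition function are
\begin{equation}\label{eq:E}
\cE=H+\frac N2G_0+\frac14\sum_{a,a'\in\cA}q_aq_{a'}G(a-a'),\qquad
\cZ_N(\beta)=\frac1{N!}\int_{X^N}e^{-\beta\cE}.
\end{equation}
Since $G(2z)=\sum_{a\in\frac12\Lambda/\Lambda}G(z-a)$, we have $\cE=\frac1{2m}\iint G(x-y)\,d\mu(x)d\mu(y)$. Here $\mu$ consists of unit charges at the $z_j$, unit charges at the $-z_j$ if $m=2$, and charges $q_a$ at the corners. Its mass is $\cN=A$. Thus every type is an exactly neutral plasma in a background of density one.

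\subsection{Partition functions at $\beta=2$}

The zeta-regularized determinant of the positive Laplacian on $T$ is $A\fd^2$ \cite{OPS88}. Passing to even functions halves each nonzero multiplicity. Hence
\begin{equation}\label{eq:det}
\frac{\det'\Delta_X}{|X|}=\fd^2\quad(m=1),\qquad \frac{\det'\Delta_X}{|X|}=\frac{2\fd}{\sqrt{\cN}}\quad(m=2).
\end{equation}

\begin{lem}\label{lem:two}
With $\gamma_1(2)=\pi^{1/8}$ and $\gamma_0(2)=\pi^{1/8}/\sqrt2$,
\[
\cZ_N(2)=\left(\frac{2\det'\Delta_X}{|X|}\right)^{1/2}(2\pi^2)^{N/2}\prod_{a\in\cA}\gamma_{n_a}(2).
\]
\end{lem}

\begin{proof}
Lemma 3.1 of \cite{Kat19}, rewritten by means of (\ref{eq:G}), states that
\[
\frac1{N!}\int_{X^N}e^{-2H}=(A/2)^{N/2}\,\fd^{-N}c^R,
\]
\[
c^A=\sqrt2\,\fd,\qquad c^D=\tfrac14,\qquad c^B=\tfrac12,\qquad c^{B^\vee}=\tfrac12\left|\frac{\eta(\tau)}{\eta(2\tau)}\right|^2,\qquad c^{BC}=c^C=1 .
\]
For type $A$ we have divided by the mean $(2\Im\tau)^{-1/2}$ of the extra factor. This is allowed because translation invariance makes $\sum_jz_j$ uniform under $\bP$.

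The lemma is stated for $\Re\tau=0$. Its proof uses the formulas of \cite{RS06}, which hold for all $\tau$, and the Gram matrix of the theta functions $M_j^{R_N}$. As Fourier series in $\Re z$, different $M_j^{R_N}$ have disjoint frequencies, and the moduli of their coefficients do not depend on $\Re\tau$. So the Gram matrix over the fundamental domain $[0,L)\times[0,L\Im\tau)$ does not depend on $\Re\tau$, and the formula holds for all $\tau$.

A translation by a half period and a change of basis bring every $(n_a)$ to one of the five cases listed. Since $\sum_{a\ne0}G(a)=-\log2$, the sum $\sum q_aq_{a'}G(a-a')$ equals $G_0-\log2$ for $C,D$, equals $G_0$ for $B,BC$, and equals $G_0+\log2+2G(L/2)$ for $B^\vee$. Finally $e^{-G(L/2)}=2|\eta(2\tau)/\eta(\tau)|^2$. Substitute these values and (\ref{eq:Gexp}) in (\ref{eq:E}).
\end{proof}

\subsection{Correlation functions and local observables}

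Fix $\beta_0,c_0>0$. We always assume that $\beta_0\le\beta\le2$, that $\ell^2\ge c_0A$, and that $N$ is large. Let $R=r\sqrt N$, where $r>0$ is any constant that is small enough in terms of $c_0$. Constants $c,C>0$ may depend on $\beta_0,c_0,r$ and on the order of a correlation function.

A \emph{centre} is a point $x_0\in T$ that is a corner or has distance at least $10R$ from $\cA$. Let $D_s\subset T$ be the disc $|z-x_0|<sR$, together with its reflection if $m=2$.

A \emph{local observable} is a real $C^1$ function $F$ of finite configurations in $\C$ that ignores the points outside $\{|u|<R\}$. If $x_0$ is a corner, the configurations are in $\C/\{\pm1\}$. We evaluate $F$ on the particles in $D_1$, in the coordinate $u=z-x_0$. Let $\|F\|$ be the supremum of $F$ and its first derivatives, in absolute value, over configurations of at most $N+1$ points.

A quantity is \emph{negligible} if it is $O(e^{-c\sqrt N})$, or $O(\|F\|e^{-c\sqrt N})$ when it involves $F$. We write $\approx$ for equality up to a negligible quantity. Powers of $N$ are absorbed by decreasing $c$.

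Let $\rho_k$ be the correlation functions of $\bP$ on $X$, and put $h(x,y)=\rho_2(x,y)-\rho_1(x)\rho_1(y)$.

\begin{lem}\label{lem:holder}
The supremum of $\rho_k$, and its H\"older constant of exponent $\min(\beta_0,1)$, are at most $CN^k$.
\end{lem}

\begin{proof}
In one variable $z_j$, on a disc $|z_j-x|<2$, we can write $e^{-\beta H}=|f(z_j)|^\beta e^{-\lambda|z_j-x|^2}$ with $f$ holomorphic and $0\le\lambda\le\pi$. By the sub-mean value property and Cauchy's estimate, its supremum and its H\"older constant on $|z_j-x|<1$ are at most $C$ times its integral over the larger disc. Apply this to $k$ variables in turn and integrate over the others.
\end{proof}

Consequently, suppose that a difference of correlation functions, smoothed at scale $\delta$, is $O(\delta^{-C}e^{-c\sqrt N})$. Taking $\delta=e^{-c'\sqrt N}$ with $c'$ small shows that it is negligible pointwise. We call this step \emph{mollification}.

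\section{Screening Estimates}

In this section $A=\cN+O(1)$. We allow a smooth real potential $U$ on $X$ such that
\[
\sigma:=\frac{\cN}{A}+\frac{\Delta U}{2\pi}\ge\frac12 .
\]

\subsection{A weighted $\db$-estimate}

For $m=1$ we lift the centre of mass to $\C$. Put
\[
M=\Big\{(z,Z)\in T^N\times\C:\ Z\equiv\sum_jz_j\bmod\Lambda\Big\},\qquad b=\frac{\beta\pi}{2A}.
\]
This is a complete flat covering of $T^N$, on which $\partial_jZ=1$. For $m=2$ put $M=T^N$ and omit all terms containing $Z$. Define
\[
\omega=\exp\Big(-\beta H-\beta\sum_jU(z_j)-b|Z|^2\Big),
\]
and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the scalar product and norm of $L^2(M,\omega)$.

Write $\alpha_j=\partial_j\alpha$. The sum $\sum_{\alpha\in\cR}\alpha_j\alpha_k$ is $N\delta_{jk}-1$ for $m=1$, and $\cN\delta_{jk}$ for $m=2$. Therefore, away from the divisor $\cD=\sum_\alpha\{\alpha=0\}$,
\begin{equation}\label{eq:curv}
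-\partial_j\db_k\log\omega=\frac{\beta\pi}{2}\sigma(z_j)\delta_{jk}.
\end{equation}

A function is \emph{symmetric} if it is invariant under permutations and, for $m=2$, under sign changes. Let $\cH\subset L^2(\omega)$ be the subspace of holomorphic symmetric functions, and $\Pi$ the orthogonal projection onto it. For $m=2$, $\cH$ consists of the constants. For $m=1$ the fibres of $Z$ are compact and connected, so $\cH$ consists of entire functions $g(Z)$. The marginal of $\omega$ in $Z$ is $e^{-b|Z|^2}$ times a positive continuous periodic function. Hence $\cH$ is the Bargmann--Fock space, with an equivalent norm.

Call a symmetric $f\in L^2(\omega)$ \emph{regular} if it is locally bounded, is $C^1$ away from $\cD$, and satisfies
\[
\|\db f\|_\sigma^2:=\sum_j\int_M\frac{|\db_jf|^2}{\sigma(z_j)}\,\omega<\infty .
\]

\begin{lem}\label{lem:dbar}
Let $E_1,E_2\subset X$ be at distance $d$. Let $f_1,f_2$ be regular, with $\db_jf_i=0$ whenever $z_j\notin E_i$. Then
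\[
|\langle f_1,(1-\Pi)f_2\rangle|\le\frac4{\pi\beta}\,e^{-\sqrt\beta\,d}\,\|\db f_1\|_\sigma\|\db f_2\|_\sigma .
\]
\end{lem}

\begin{proof}
Choose a smooth radial probability density $\chi_\varepsilon$, supported in $|z|\le\varepsilon$, with $|z|^2\chi_\varepsilon(z)\le\varepsilon$. This is possible because $|z|^{-2}$ is not integrable at $0$. Put
\[
\omega_\varepsilon=\omega\exp\Big(-(2-\beta)\sum_\alpha(G-G*\chi_\varepsilon)(\alpha)\Big).
\]
Let $S$ be the canonical section of $\mathcal O(\cD)$. Setting $|S|^2=\omega_\varepsilon$ defines a smooth Hermitian metric on this line bundle, with bounded curvature
\[
\Theta_{jk}=\frac{\beta\pi}2\sigma(z_j)\delta_{jk}+\frac{(2-\beta)\pi}2\sum_\alpha\chi_\varepsilon(\alpha)\alpha_j\alpha_k .
\]
Normalize $|d\bar z_j|=1$. Since $M$ is flat and complete, the Bochner--Kodaira identity says that the quadratic form of $\Box=\db\db^*+\db^*\db$ on $(0,1)$-forms is
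\begin{equation}\label{eq:BK}
\sum_{j,k}\int\db_ku_j\,\overline{\db_kv_j}+\sum_{j,k}\int\Theta_{jk}\,u_j\overline{v_k},
\end{equation}
and compactly supported smooth forms are a core \cite[Ch.~VII, VIII]{Dem}. Products of sections are taken in the metric just defined. As $\beta\le2$, the operator $\Box$ is bounded below by $\beta\pi/4$.

Since $f_i$ is locally bounded, $\db(f_iS)=(\db f_i)S$ holds across $\cD$. Put $u=\Box^{-1}\db(f_2S)$. Then $f_2S-\db^*u$ is the projection of $f_2S$ onto the holomorphic $L^2$ sections. It has the form $gS$, where $g$ is symmetric and has at most simple poles along $\cD$. Each component of $\cD$ is fixed pointwise by a reflection in the symmetry group, and an invariant function cannot have a simple pole on it. So $g\in\cH$. Writing $\Pi_\varepsilon$ for the projection onto $\cH$ in $L^2(\omega_\varepsilon)$, we obtain
\begin{equation}\label{eq:HS}
\langle f_1,(1-\Pi_\varepsilon)f_2\rangle_{\omega_\varepsilon}=\sum_j\int(\db_jf_1)S\;\overline{u_j}.
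\end{equation}

Let $\phi=\sqrt\beta\min(d,\dist(\cdot,E_2))$ and $\phi_j=\phi(z_j)$. We test the equation for $u$ against $v_j=e^{2\phi_j}u_j$ and take real parts. Completing the square and using $|\db\phi|^2\le\beta/4$, we see that the first sum in (\ref{eq:BK}) is at least $-\frac\beta4\sum_j\int e^{2\phi_j}|u_j|^2$.

The forms $\alpha=z_i-a$ contribute nonnegative terms to the second sum. For $\alpha=z_i\pm z_j$,
\[
\Re\big[(u_i\pm u_j)\overline{(v_i\pm v_j)}\big]\ge-(e^{\phi_i}-e^{\phi_j})^2|u_i||u_j| .
\]
On the support of $\chi_\varepsilon(\alpha)$ we have $(e^{\phi_i}-e^{\phi_j})^2\le C|\alpha|^2e^{\phi_i+\phi_j}$. So these forms together contribute at least $-CN\varepsilon\sum_j\int e^{2\phi_j}|u_j|^2$. Since $\pi\sigma/4\ge\pi/8>1/4$, for small $\varepsilon$ we get
\[
\frac{\beta\pi}4\sum_j\int\sigma(z_j)e^{2\phi_j}|u_j|^2\le\Re\sum_j\int(\db_jf_2)S\;\overline{u_j}.
\]
On the right we used $\phi=0$ on $E_2$. Apply the Cauchy--Schwarz inequality here and in (\ref{eq:HS}), where $\phi=\sqrt\beta\,d$ on $E_1$. This proves the assertion for $\omega_\varepsilon$.

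Let $\varepsilon\to0$. We have $\omega_\varepsilon\le(1+o(1))\omega$, and $e^{b|Z|^2}\omega_\varepsilon\to e^{b|Z|^2}\omega$ uniformly. Hence the scalar products induced on $\cH$ converge in norm, $\Pi_\varepsilon f_2\to\Pi f_2$, and the inequality passes to the limit.
\end{proof}

\subsection{The centre of mass}

Let $U=0$. Put $g_\xi=e^{b\bar\xi Z}$ for $m=1$, and $g_\xi=1$ for $m=2$. Let $\bE_\xi$ denote expectation for the normalized measure $|g_\xi|^2\omega$. For $m=1$, the variable $Z$ is Gaussian with mean $\xi$ under this measure. For functions on $X^N$, the average of $\bE_\xi$ over $\xi\in T$ is $\bE$.

\begin{lem}\label{lem:com}
Let $U=0$ and let $F$ be local. For all $g\in\cH$,
\[
\|\Pi((F-\bE F)g)\|_2\le Ce^{-c\sqrt N}\|F\|\,\|g\|_2 .
\]
\end{lem}

\begin{proof}
For $m=2$ the left side is zero. Let $m=1$ and, by translation, $x_0=0$. Multiply $z$ by a radial cutoff equal to $1$ on $D_3$ and supported in $D_4$. Average the result over translations by a centred fundamental cell of $\Lambda/N$, and call it $\zeta$. Then $\zeta(z)=z$ on $D_2$, and the sum of the translates of $\zeta$ by $(\Lambda/N)/\Lambda$ is zero. Translating all particles by an element of $\Lambda/N$ preserves $\bP$ and $Z\bmod\Lambda$. So $Y=\sum_j\zeta(z_j)$ has conditional mean zero given $Z$.

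Since $\Pi(\bar Zg_\xi)=\bar\xi g_\xi$, the projection $\Pi$ annihilates both $Yg_\xi$ and $(\bar Y-\bar Z+\bar\xi)g_\xi$. Both functions are annihilated by $\db_j$ when $z_j\in D_2$. Lemma \ref{lem:dbar}, with $f_1=Fg_\xi$, gives
\[
\bE_\xi[F\bar Y]\approx0,\qquad \bE_\xi[F(Y-Z+\xi)]\approx0 .
\]
As $F$ is real, it follows that $\partial_{\bar\xi}\bE_\xi F=b\,\bE_\xi[F(Z-\xi)]\approx0$.

Write $\bE[F\mid Z]=\sum_kF_ke^{ik\cdot Z}$, where $k\cdot\Lambda\subset2\pi\Z$. Then $F_0=\bE F$ and $\bE_\xi F=\sum_kF_ke^{-|k|^2/4b}e^{ik\cdot\xi}$. For $k\neq0$ we conclude that
\[
|F_k|\le\|F\|\min\big(1,\epsilon\,e^{|k|^2/4b}\big)\le\|F\|\,\epsilon^{1/4}e^{|k|^2/16b},\qquad \epsilon=Ce^{-c\sqrt N}.
\]
The operator $g\mapsto\Pi(e^{ik\cdot Z}g)$ is $e^{-|k|^2/8b}$ times a unitary Weyl translation. The norm to be estimated is therefore at most $\|F\|\|g\|_2\,\epsilon^{1/4}\sum_ke^{-|k|^2/16b}$. The last sum is bounded, because $b$ is of order $1/A$.
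\end{proof}

Splitting $f=\Pi f+(1-\Pi)f$ and applying the two lemmas gives the following.

\begin{prop}\label{prop:screen}
Let $U=0$, let $F$ be local and $g\in\cH$. If $f$ is regular and $\db_jf=0$ whenever $z_j\in D_2$, then
\[
|\langle(F-\bE F)g,f\rangle|\le Ce^{-c\sqrt N}\|F\|\,\|g\|_2\big(\|f\|_2+\|\db f\|_\sigma\big).
\]
\end{prop}

\subsection{Ward identities}

We allow a general $U$ again. Let $\psi,v$ be smooth complex functions on $T$, with $\psi$ odd and $v$ even if $m=2$. For $g\in\cH$ define
\[
\nabla_jg=\partial_jg+g\,\partial_j\log\omega,\qquad
Wg=-\sum_j\big[(\partial\psi)(z_j)g+\psi(z_j)\nabla_jg+\beta v(z_j)g\big].
\]
Write $\psi\cdot\nabla F=\sum_j(\psi(z_j)\partial_j+\bar\psi(z_j)\db_j)F$.

\begin{lem}\label{lem:ward}
The map $W:\cH\to L^2(\omega)$ is bounded, and $Wg$ is regular. For real $F\in C^1(X^N)$,
\begin{align}
2\Re\langle Wg,Fg\rangle&=\int\Big(\psi\cdot\nabla F-2\beta F\sum_j\Re v(z_j)\Big)|g|^2\omega,\label{eq:W1}\\
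\db_j(Wg)&=-(\partial\db\psi)g-(\db\psi)\nabla_jg+\beta\Big(\frac{\pi\sigma\psi}2-\db v\Big)g,\label{eq:W2}\\
\|\nabla_jg\|_2^2&=\frac{\beta\pi}2\int\sigma(z_j)|g|^2\omega .\label{eq:W3}
\end{align}
In (\ref{eq:W2}) the coefficients are evaluated at $z_j$.
\end{lem}

\begin{proof}
The function $\sum_j\alpha_j\psi(z_j)$ vanishes on $\{\alpha=0\}$, so $\sum_j\psi(z_j)\partial_jH$ is bounded. The map $g\mapsto g'-b\bar Zg$ is bounded from the Bargmann--Fock space to $L^2$. Hence $W$ is bounded and $Wg$ is locally bounded. Integration by parts gives (\ref{eq:W1}), and (\ref{eq:curv}) gives (\ref{eq:W2}). Moreover,
\[
\partial_j\db_j(|g|^2\omega)=|\nabla_jg|^2\omega-\frac{\beta\pi}2\sigma(z_j)|g|^2\omega .
\]
This holds in the sense of distributions, because $\omega$ vanishes to the positive order $\beta$ on $\cD$. Integrating against cutoffs in $Z$ that increase to $1$ gives (\ref{eq:W3}), and hence regularity.
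\end{proof}

We shall use the following choice. Suppose that $\sigma$ is constant on $D_3$, and that $V$ is a smooth real function on $X$ with constant Laplacian $\lambda$ on $D_3$. On that disc, $V=\lambda|z-x_0|^2/4+2\Re k$ with $k$ holomorphic and $k(x_0)$ real. Let $\chi$ be a radial cutoff equal to $1$ on $D_2$ and supported in $D_3$. Put
\begin{equation}\label{eq:choice}
\psi=\frac{\lambda(z-x_0)\chi}{4\pi\sigma},\qquad v=\frac V2+i\chi\,\Im k,
\end{equation}
extended by parity if $m=2$. Then $2\Re v=V$. On $D_2$ we have $\db\psi=0$ and $\db v=\pi\sigma\psi/2$. By (\ref{eq:W2}), $\db_j(Wg)=0$ for $z_j\in D_2$.

Take $U=0$ and $A=\cN$, and let $V$ have $C^2$ norm at most $N^C$. Apply (\ref{eq:W1}) to $F-\bE F$ and $g_\xi$, use Proposition \ref{prop:screen} with (\ref{eq:W3}), and average over $\xi$. For local $F$ we obtain
\begin{equation}\label{eq:sumrule}
\Cov\Big(F,\sum_jV(z_j)\Big)\approx\frac{\lambda}{4\pi\beta}\,\bE\big[(z-x_0)\cdot\nabla F\big].
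\end{equation}

\section{Point Processes with an Infinite Number of Points}

\subsection{Changing the lattice}

\begin{prop}\label{prop:shape}
Fix $N$, $m$ and $(n_a)$, and let $F$ be local. Up to a negligible error, $\bE F$ does not depend on the lattice of area $\cN$. Among the centres that are not corners, it does not depend on $x_0$ either. Here corners and their labels are carried along by the linear map that changes the lattice.
\end{prop}

\begin{proof}
Join the two situations by a path $(B_t\Lambda,x_t)$ with $B_t\in SL_2(\R)$. We may take it of bounded length on the scale $\sqrt N$, with the standing assumptions valid along it for a smaller $c_0$. It suffices to bound the derivative at a time at which, after renaming, $B_t$ is the identity and $x_t=x_0$.

Write $\dot Bz=\kappa_1z+\kappa\bar z$, where $\Re\kappa_1=0$. Changing variables by $B_t$ gives
\[
\frac d{dt}\bE F=\bE[\psi\cdot\nabla F]-\beta\Cov(F,\dot H).
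\]
Here $\psi=\kappa_0+\kappa_1u+\kappa\bar u$ on $D_2$, with $u=z-x_0$, and $\kappa_0=0$ if $x_0$ is a corner. Differentiating the Fourier series $G=\frac{2\pi}A\sum_{k\ne0}|k|^{-2}e^{ik\cdot z}$ gives
\[
\dot H=2\Re\Big(\kappa\sum_\alpha\Gamma(\alpha)\Big),
\]
where $\Gamma$ is the mean-zero solution of $\db\Gamma=\partial G$. The function $\Gamma$ is even and bounded; near $0$ it is $-\bar z/(2z)$ plus a smooth function. On $D_2$ put
\[
v=\frac\pi2\Big(\kappa_0\bar u-\bar\kappa_0u+\kappa_1|u|^2+\frac{\kappa\bar u^2-\bar\kappa u^2}2\Big).
\]
This is purely imaginary, and $\db v=\pi\psi/2$. Extend $\psi$ and $v$ by a real cutoff and by parity. Define
\[
f=Wg_\xi-\kappa\Big(\beta\sum_\alpha\Gamma(\alpha)+\frac b2(\bar Z-\bar\xi)^2\Big)g_\xi .
\]
Then $\db_jf=\db_j(Wg_\xi)+\kappa\nabla_jg_\xi$, which vanishes for $z_j\in D_2$ by (\ref{eq:W2}). By (\ref{eq:W3}), $\|f\|_2+\|\db f\|_\sigma\le N^C\|g_\xi\|_2$. Proposition \ref{prop:screen} and (\ref{eq:W1}) now give
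\[
\bE_\xi[\psi\cdot\nabla F]-\beta\,\bE_\xi[(F-\bE F)\dot H]\approx b\,\Re\Big(\kappa\,\bE_\xi[(F-\bE F)(\bar Z-\bar\xi)^2]\Big).
\]
The right side is negligible by Lemma \ref{lem:com}, since $(Z-\xi)^2g_\xi\in\cH$. Average over $\xi$.
\end{proof}

\subsection{Changing the number of particles and the type}

Let $p\notin D_{10}$ be a corner, or a point at distance at least $10R$ from $\cA$. Put $S_p=\{p\}$ for $m=1$ and $S_p=\{p,-p\}\subset T$ for $m=2$. Fix a smooth radial probability density $\varrho$ supported in the unit disc. Set $\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$ and
\[
P_\delta=\sum_{p'\in S_p}(G*\varrho_\delta)(\cdot-p').
\]
The potential $U=-tP_\delta$, $t\ge0$, is that of an attractive charge. For this potential,
\[
\sigma=\sigma_t+t\sum_{p'\in S_p}\varrho_\delta(\cdot-p'),\qquad \sigma_t=\frac{\cN-t|S_p|}{A}.
\]
Let $F_t$ be $F$ evaluated on the configuration dilated by $\sqrt{\sigma_t}$ about $x_0$. This changes the radius $R$ by a harmless factor $1+O(1/N)$.

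\begin{lem}\label{lem:transport}
Let $A=\cN+O(1)$, $0\le t\le C$, $e^{-N^3}\le\delta\le1$ and $U=-tP_\delta$. For every nonzero $g\in\cH$,
\[
\|g\|_2^{-2}\int F_t\,|g|^2\omega\approx\bE F,
\]
where $\bE$ refers to the normalized model with the same $N$, $(n_a)$ and shape.
\end{lem}

\begin{proof}
Join $0$ to $U$ by a path $U_s$ in two stages. First increase the charge from $0$ to $t$, keeping the smearing radius equal to $1$. Then decrease the logarithm of the radius to $\log\delta$ at unit speed. The length of the path is $O(N^3)$. Write $F^s$ for the corresponding dilate of $F$. Let $W_s$ be given by (\ref{eq:choice}) with $V=\dot U_s$. On $D_3$ we have $\lambda=2\pi\dot\sigma$, so $\frac d{ds}F^s=\psi\cdot\nabla F^s$.

We claim that $\|\db(W_sg)\|_\sigma\le N^C\|g\|_2$. In the first stage $\sigma$ is bounded, and the claim follows from (\ref{eq:W2}) and (\ref{eq:W3}). In the second stage $\psi=0$ and $v=\dot U_s/2$. Let $\delta'$ be the current radius. By Newton's theorem, $|\nabla\dot U_s|$ vanishes except near the points $p'\in S_p$, where
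\[
|\nabla\dot U_s|=2\pi t\,|z-p'|\,\varrho_{\delta'}(z-p').
\]
Thus $|\db v|^2\le C\sigma$, uniformly in $\delta'$, and the claim follows again.

The operators $\Pi_sW_s$ on $\cH$ are bounded and piecewise norm continuous in $s$. Solve $\dot g_s=-\Pi_sW_sg_s$ backwards from the given $g$. By (\ref{eq:W1}),
\[
\frac d{ds}\int F^s|g_s|^2\omega_s=2\Re\langle(1-\Pi_s)W_sg_s,\,F^sg_s\rangle .
\]
Taking $F=1$ shows that $\|g_s\|_2$ is constant. For local $F$, the right side is $\|g_s\|_2^2$ times a negligible quantity, by Lemma \ref{lem:dbar} and the claim. At $s=0$ apply Lemma \ref{lem:com} and rescale the lattice to area $\cN$.
\end{proof}

\begin{prop}\label{prop:N}
For normalized models and local $F$, the expectation $\bE F$ changes by a negligible amount when $N$ is replaced by $N+1$, or when $n_a$ is changed at a corner $a\ne x_0$.
\end{prop}

\begin{proof}
Fix a lattice of area $\cN$ and let $\delta=e^{-N^3}$. For the first assertion, take $p\notin\cA$ and $t=2/\beta+1/2$. We compare two systems on this lattice:
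\begin{itemize}
\item[(I)] $N+1$ particles, with $U=-tP_\delta$ and $g=1$;
\item[(II)] $N$ particles, with $U=-(t-1)P_\delta$ and $g=e^{-b\bar pZ}$.
\end{itemize}
They have the same value of $\sigma$ on $D_3$. In (I), one particle is trapped at $p$ and cancels one unit of the attractive charge. Appendix A shows that the law of the other $N$ particles is within negligible total variation distance of (II). Lemma \ref{lem:transport}, applied to both systems, gives the assertion.

For the second assertion, start from $n_a=1$ and take $p=a$, $t=1$, $g=1$. The factor $\exp(-\beta(G-G*\varrho_\delta)(z-a))$ is bounded, and equals $1+O(\delta^2)$ for $|z-a|>\delta$. So the weight is within $\delta^2e^{CN^2}$, in $L^1$, of the weight with $n_a=0$ and $U=0$. The total masses are at least $e^{-CN}$ by Jensen's inequality. Apply Lemma \ref{lem:transport} to both systems again.
\end{proof}

\subsection{The limits}

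Give the centre $x_0$ a label $\sharp$. Put $\sharp=A$ if $m=1$. For $m=2$, put $\sharp=C$ at a corner with $n_{x_0}=1$, $\sharp=D$ at a corner with $n_{x_0}=0$, and $\sharp=\rb$ (bulk) otherwise.

\begin{thm}\label{thm:limit}
Let $0<\beta\le2$. There are point processes $\Xi^\sharp_\beta$, on $\C$ for $\sharp=A,\rb$ and on $\C/\{\pm1\}$ for $\sharp=C,D$, whose correlation functions satisfy
\[
\rho_k(x_0+u_1,\dots,x_0+u_k)=\rho_k^\sharp(u_1,\dots,u_k)+O(e^{-c\sqrt N}),\qquad |u_i|\le R/2 .
\]
They depend only on $\beta$ and $\sharp$. They are rotation invariant, and for $\sharp=A,\rb$ also translation invariant. Seen from the origin, the seven types converge in law as follows:
\[
A_{N-1}\Longrightarrow\Xi^A_\beta,\qquad B_N,\ B_N^\vee,\ C_N,\ C_N^\vee,\ BC_N\Longrightarrow\Xi^C_\beta,\qquad D_N\Longrightarrow\Xi^D_\beta .
\]
\end{thm}

\begin{proof}
For each label fix a reference shape, type and centre. By Propositions \ref{prop:shape} and \ref{prop:N} and mollification, the correlation functions of any model are negligibly close, in the stated window, to those of the reference model. The same holds for the reference models with $N$ and $N+1$ particles. The sum $\sum_{N'\ge N}e^{-c\sqrt{N'}}$ is negligible, so the limits exist and have the stated rate. Rotating the lattice and moving the centre gives the invariances.

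The same argument applies to $F=\exp(-\sum_j\varphi(z_j-x_0))$ with $0\le\varphi\in C_c^\infty$, for which $\|F\|$ is bounded. So the Laplace functionals converge. The locally uniform convergence of the $\rho_k$ gives tightness and identifies the correlation functions of the limit.
\end{proof}

\begin{rem}\label{rem:com}
The weight $(Q^{A_{N-1}})^{\beta/2}$ is $e^{-\beta H}$ times a bounded periodic function of $Z/L$. That factor multiplies the partition function by its mean. It does not affect the limit law. Indeed, the proof of Lemma \ref{lem:com} shows that every nonconstant Fourier coefficient of the bounded function $\bE[F\mid Z]$ tends to zero. At $\beta=2$, the pattern of degeneration in Theorem \ref{thm:limit} is the one found in \cite[Theorems 3.4 and 3.5]{Kat19}.
\end{rem}

The next proposition contains the perfect screening and Stillinger--Lovett sum rules; see \cite{Mar88} for their history. Put $h^\sharp=\rho_2^\sharp-\rho_1^\sharp\otimes\rho_1^\sharp$ and $s^\sharp=\rho_1^\sharp-1$.

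\begin{prop}\label{prop:rules}
{\rm(i)} For $\sharp=A,\rb$ we have $\rho_1^\sharp=1$, $h^\sharp(x,y)=O(e^{-c|x-y|})$, and
\[
\int_\C h^\sharp(0,y)\,dy=-1,\qquad\int_\C|y|^2h^\sharp(0,y)\,dy=-\frac2{\pi\beta}.
\]
{\rm(ii)} For $\sharp=C,D$ we have $s^\sharp(x)=O(e^{-c|x|})$ and $h^\sharp(x,y)=O(e^{-c\min|x\pm y|})$. If $|x-y|\le|x|/20$, then $h^\sharp(x,y)-h^\rb(x,y)=O(e^{-c|x|})$. Moreover,
\[
\int_{\C/\pm}h^\sharp(x,y)\,dy=-\rho_1^\sharp(x),\qquad \int_\C s^C=-\frac12,\qquad\int_\C s^D=\frac12 .
\]
{\rm(iii)} In every normalized model, $|h(x,y)|\le Ce^{-c\dist_X(x,y)}$. If $m=2$, then also $|\rho_1(x)-1|\le Ce^{-c\dist(x,\cA)}$.
\end{prop}

\begin{proof}
First, $h(x,y)\approx0$ when $\dist_X(x,y)$ is at least a fixed multiple of $\sqrt N$. To see this, choose a centre and a small $r$ such that $x\in D_{1/2}$ and $y\notin D_3$. Apply Proposition \ref{prop:screen} to linear statistics concentrated near $x$ and near $y$, average over $\xi$, and mollify.

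Theorem \ref{thm:limit}, with $N$ of order $|x-y|^2$, now gives the decay in (i). For (ii), choose $N$ so that $|x|=R/4$. Then $x$ lies in the window of a corner, and is itself a bulk centre for a smaller $r$. Comparing the two limits gives $\rho_1^\sharp(x)-\rho_1^\rb=O(e^{-c|x|})$ and the estimate of $h^\sharp-h^\rb$. Here we may use radius $|x|/10$ for the bulk centre. When $\min|x\pm y|\ge|x|/20$, take $N$ of order $(|x|+|y|)^2$ and use the first paragraph. This proves the decay of $h^\sharp$.

For $m=1$ we have $\rho_1=1$ by translation invariance. For $m=2$,
\[
2N=\int_T\rho_1\approx\cN\rho_1^\rb+\sum_{a\in\cA}\int_\C\big(\rho_1^{\sharp(a)}-\rho_1^\rb\big).
\]
So $\rho_1^\rb=1$. The cases in which all $n_a$ are equal give the integrals of $s^C$ and $s^D$. Part (iii) follows from these estimates and Theorem \ref{thm:limit}. The exact identity $\int_Xh(x,y)\,dy=-\rho_1(x)$ then passes to the limit.

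Finally use (\ref{eq:sumrule}) with $V=|z-x_0|^2$ on $D_3$ and $F=\sum_j\varphi(z_j-x_0)$, for fixed $\varphi\in C_c^\infty$. For $\sharp=A,\rb$, the left side tends to $\int\varphi\cdot\int|y|^2h^\sharp(0,y)\,dy$, because $h^\sharp(0,\cdot)$ is radial with integral $-1$. The right side tends to $(\pi\beta)^{-1}\int x\cdot\nabla\varphi=-2(\pi\beta)^{-1}\int\varphi$.
\end{proof}

\section{Free Energy and Relationship to the Gaussian Free Field}

\subsection{The mean energy}

Put $e_1(\beta)=-\int\log|y|\,h^A(0,y)\,dy$ and $e_2(\beta)=-\int\log|y|\,h^\rb(0,y)\,dy$.

\begin{lem}\label{lem:energy}
There are functions $k_0,k_1$ of $\beta$ alone such that, in every normalized model,
\[
\bE\,\cE\approx\frac N2e_m(\beta)-\frac1{2\beta}+\sum_{a\in\cA}k_{n_a}(\beta).
\]
\end{lem}

\begin{proof}
Define
\[
\Psi(x)=\int_XK(x,y)h(x,y)\,dy+\rho_1(x)\big(G_0+(m-1)G(2x)\big).
\]
Using $G(2x)=\sum_aG(x-a)$ when $m=2$, we obtain $\bE\,\cE=\frac12\int_X\Psi+J$, where
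\[
J=\frac12\iint_{X^2}K\,\rho_1\otimes\rho_1+\sum_aq_a\int_XG(x-a)\rho_1(x)\,dx+\frac14\sum_{a,a'}q_aq_{a'}G(a-a').
\]
For $m=1$ we have $J=0$. Below we use Theorem \ref{thm:limit} and Proposition \ref{prop:rules} to truncate integrals at distances of order $R$, and to replace correlation functions by their limits. All the resulting errors are negligible.

\emph{Step 1: away from the corners.} Suppose that $m=1$ or $\dist(x,\cA)\ge R/8$. Near $y=x$, the function $y\mapsto K(x,y)+\log|x-y|$ has Laplacian $2\pi m/A$. Its value at $y=x$ is $G_0+(m-1)G(2x)$. We integrate it against a radial function with the moments given in Proposition \ref{prop:rules}(i). This yields
\begin{equation}\label{eq:bulk}
\Psi(x)\approx e_m+\frac{\pi m}{2A}\Big(-\frac2{\pi\beta}\Big)=e_m-\frac m{\beta A}.
\end{equation}
This proves the lemma for $m=1$. From now on $m=2$.

\emph{Step 2: near a corner.} Use coordinates centred at a corner with label $\sharp$. Put
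\[
e^\sharp(x)=-\int_{\C/\pm}\log|x^2-y^2|\,h^\sharp(x,y)\,dy-\rho_1^\sharp(x)\log|2x| .
\]
Proposition \ref{prop:rules} and the mean value property of $y\mapsto\log|x+y|$ show that $e^\sharp(x)-e_2=O(e^{-c|x|})$ as $x\to\infty$. Let $|x|\le R/4$, and restrict $y$ to $|y|\le R/2$. By (\ref{eq:Gexp}),
\begin{align*}
\Psi(x)\approx{}&e^\sharp(x)+\frac\pi A\Big(|x|^2\rho_1(x)+\int|y|^2h(x,y)\,dy\Big)\\
&+\Re\Big(w(2x)\rho_1^\sharp(x)+\int\big[w(x-y)+w(x+y)\big]h^\sharp(x,y)\,dy\Big),
\end{align*}
where the error is negligible after integration in $x$. Integrate against a radial cutoff $\chi$ equal to $1$ for $|x|\le R/8$ and supported in $|x|\le R/4$. The second line contributes zero, because $\rho_1^\sharp$ and $h^\sharp$ are rotation invariant and $w$ is holomorphic with $w(0)=0$.

By (\ref{eq:sumrule}), with $F=\sum_j\chi(z_j)$ and $V=|z|^2$, the middle term contributes, up to a negligible error,
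\[
\frac1{\beta A}\int(x\cdot\nabla\chi)\,\rho_1\approx-\frac2{\beta A}\int\chi .
\]
Here we used $\rho_1\approx1$ on the support of $\nabla\chi$. Combining this with (\ref{eq:bulk}) and $|X|=A/2$ gives
\[
\int_X\Psi\approx|X|e_2-\frac1\beta+\sum_a\int_{\C/\pm}\big(e^{\sharp(a)}-e_2\big).
\]

\emph{Step 3: the term $J$.} Since $G$ has mean zero, $J\approx\frac14\sum_{a,a'}\iint G(x-y)\,d\mu_a(x)d\mu_{a'}(y)$. Here $\mu_a$ is the measure $q_a\delta_a+s^{\sharp(a)}(x-a)\,dx$ on $|x-a|\le R/2$. It is radial, and its mass is negligible by Proposition \ref{prop:rules}(ii).

For $a\ne a'$, the kernel is a harmonic function of $x-y$ plus $\pi|x-y|^2/(2A)$. Its integral against two radial measures of mass zero vanishes. For $a=a'$ the same argument removes everything in (\ref{eq:Gexp}) except the logarithm. Thus
\[
J\approx-\frac14\sum_a\Big(\iint_{\C^2}\log|x-y|\,s^{\sharp(a)}(x)s^{\sharp(a)}(y)\,dx\,dy+2q_a\int_\C\log|x|\,s^{\sharp(a)}(x)\,dx\Big).
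\]
Finally $|X|=N+\frac12\sum_aq_a$. Each term attached to a corner $a$ depends only on $n_a$ and $\beta$, and their sum defines $k_{n_a}$.
\end{proof}

\subsection{The partition function}

\begin{thm}\label{thm:main}
There are functions $f:(0,2]\to\R$ and $\gamma_0,\gamma_1:(0,2]\to(0,\infty)$ with the following property. For the torus, and for $T/\{\pm1\}$ with any $(n_a)\in\{0,1\}^4$, and in particular for all seven types,
\[
\cZ_N(\beta)=\left(\frac{\beta\det'\Delta_X}{|X|}\right)^{1/2}e^{-Nf(\beta)}\prod_{a\in\cA}\gamma_{n_a}(\beta)\,\Big(1+O(e^{-c\sqrt N})\Big).
\]
The error is uniform for $\beta$ in compact subsets of $(0,2]$ and $\tau$ in compact subsets of the upper half plane.
\end{thm}

\begin{proof}
We have $\partial_\beta\log\cZ_N=-\bE\,\cE$. Lemma \ref{lem:energy} is uniform on $[\beta_0,2]$. It also shows that $e_m,k_0,k_1$ are continuous there, being uniform limits of continuous functions. Integrate it from $\beta$ to $2$ and use Lemma \ref{lem:two}. The term $-1/(2\beta)$ turns the factor $\sqrt2$ into $\sqrt\beta$. We obtain the formula with
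\[
f_m(\beta)=-\frac12\log(2\pi^2)-\frac12\int_\beta^2e_m,\qquad
\gamma_n(\beta)=\gamma_n(2)\exp\int_\beta^2k_n,
\]
where $f_m$ stands in place of $f$. Appendix B shows that $f_1=f_2$.
\end{proof}

\begin{rem}
By (\ref{eq:det}), for $m=2$ the theorem reads
\[
\log\cZ_N=-Nf(\beta)-\tfrac14\log\cN+\tfrac12\log\big(2\beta\sqrt{\Im\tau}\,|\eta(\tau)|^2\big)+\sum_a\log\gamma_{n_a}(\beta)+O(e^{-c\sqrt N}).
\]
In both cases there is no term of order $\sqrt N$ and no correction by a negative power of $N$. The dependence on $\tau$ is modular invariant.
\end{rem}

\begin{rem}
Up to normalization, the partition function of the GFF on $X$ is $(|X|/\det'\Delta_X)^{1/2}$. So the plasma contains its inverse, for every type. In \cite[Section 4.4]{Kat19}, the $\eta$-term appears with the opposite sign for types $C$ and $D$. The Gibbs measures there are the same as ours at $\beta=2$, but the energy differs from (\ref{eq:E}) by a constant that depends on $\tau$.
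\end{rem}

\section{Concluding Remarks}

We have extended the free energy formulas and the Ginibre-type limits of the seven elliptic processes from $\beta=2$ to $0<\beta\le2$. The determinantal structure was used only to supply the initial value in Lemma \ref{lem:two}.

The prediction of \cite{JMP94} concerns the whole fluid phase, and we have not proved it for any $\beta>2$. In that range the second term of $\Theta_{jk}$ in Lemma \ref{lem:dbar} is negative, and our argument gives no lower bound on $\Box$. We have also not treated curved surfaces, or the strip limits of \cite{Kat19}, in which the shape of the torus degenerates. We expect that $\Xi^A_\beta=\Xi^\rb_\beta$ and that both agree with the process constructed in \cite{BL26}. These identifications are neither proved nor used here.

\appendix

\section{Trapping a Particle}

We compare the systems (I) and (II) in the proof of Proposition \ref{prop:N}. For $m=1$, projecting $M$ to the torus replaces $e^{-b|Z|^2}$ by $\Phi(Z)=\sum_{\lambda\in\Lambda}e^{-b|Z+\lambda|^2}$. This function is Lipschitz and lies between two positive constants. System (II) carries the factor $\Phi(Z+p)$, up to a constant. For $m=2$ put $\Phi=1$. We show that both laws are close to the normalization of
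\[
\omega_*=\Phi\Big(p+\sum_{j=1}^Nz_j\Big)\exp\Big(-\beta H_N+\beta(t-1)\sum_{j=1}^NK(z_j,p)\Big),
\]
where $H_N$ is the $N$-particle energy. By Jensen's inequality, $\int\omega_*\ge e^{-CN}$. Since $G\ge-C$, we have $e^{-\beta H_N}\le e^{CN^2}$.

Let $d(z)$ be the distance from $z$ to $S_p$, and put $\varpi=e^{\beta tP_\delta}$ and $I=\int_X\varpi$. Since $\beta t=2+\beta/2$, the function $\varpi$ is comparable to $\max(d,\delta)^{-2-\beta/2}$, up to factors $N^{\pm C}$. So the set $\{d>\delta^{1/2}\}$ carries a fraction at most $N^C\delta^{\beta/4}$ of $I$.

In (I), call $z_0$ the particle closest to $S_p$. The weight is
\[
\varpi(z_0)\,B\,e^{-\beta H_N}\prod_{j=1}^N\Big[\varpi(z_j)e^{-\beta K(z_j,z_0)}\Big].
\]
The bounded factor $B$ consists of $\Phi$ and the interaction of $z_0$ with the corners. Since $\dist_X(z_j,z_0)\le2d(z_j)$, each bracket is at most $N^Cd(z_j)^{-2+\beta/2}$, which is integrable. Hence the configurations with $d(z_0)>\delta^{1/2}$, or with $d(z_j)<\delta^{1/4}$ for some $j\ge1$, have weight at most $I\delta^{\beta/8}e^{CN^2}$.

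On the remaining set, each bracket is $e^{\beta(t-1)K(z_j,p)}(1+O(\delta^{1/4}))$. The factor $B$ equals its value at $z_0=p$ times $1+O(\delta^{1/4})$. Integrate over $z_0$ and divide by $I$. The result is within $\delta^{\beta/8}e^{CN^2}$, in $L^1$, of $B_0\,\omega_*$, where $B_0\ge c$ is a constant.

In (II), the one-particle factor $e^{\beta(t-1)P_\delta}$ obeys the same integrable bound. It equals $e^{\beta(t-1)K(\cdot,p)}(1+O(\delta^2))$ where $d>\delta$. So that weight is equally close to a constant multiple of $\omega_*$. Since $\delta=e^{-N^3}$, both total variation distances are negligible, as is the probability in (I) that $d(z_0)>\delta^{1/2}$.

\section{Equality of the Bulk Free Energies}

Let $L=\sqrt N$. Compare the model $m=2$ on $\Lambda=L(\Z+2i\Z)$, with $\sum_an_a=2$, and the model $m=1$ on $L(\Z+i\Z)$. Primes refer to the second model. Both are normalized, and both surfaces have the fundamental domain $\Omega=[0,L)^2$. By Jensen's inequality,
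\[
-\beta\,\bE'[\cE-\cE']\le\log\cZ_N-\log\cZ_N'\le-\beta\,\bE[\cE-\cE'].
\]
It suffices to show that both expectations are $o(N)$. Put $\widetilde K=K-K'$ and $\widetilde G_0=G_0-G_0'=O(1)$. Then
\[
\cE-\cE'=\sum_{i<j}\widetilde K(z_i,z_j)+\frac N2\widetilde G_0+\sum_{i,a}n_aG(z_i-a)+O(\log N).
\]
Let $\rho_1$ and $h$ belong to either model. By Proposition \ref{prop:rules}(iii), $\rho_1-1$ is bounded in $L^1$ and in $L^\infty$. The functions $\widetilde K(x,\cdot)$, $G(\cdot-a)$ and $G(2\,\cdot)$ have mean zero on $\Omega$. So $\iint\widetilde K\rho_1\otimes\rho_1$, $\int G(x-a)\rho_1$ and $\int G(2x)\rho_1$ are all $O(\log N)$.

Suppose that $d=\dist(x,\partial\Omega)\ge\log^2N$. On $|y-x|\le d/2$, the function $\widetilde K(x,\cdot)$ is smooth with gradient $O(1/d)$, and $\widetilde K(x,x)=\widetilde G_0+G(2x)$. The decay of $h$ and the identity $\int h(x,y)\,dy=-\rho_1(x)$ give
\[
\int_\Omega\widetilde K(x,y)h(x,y)\,dy=-\big(\widetilde G_0+G(2x)\big)\rho_1(x)+O(1/d).
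\]
For the remaining $x$, which fill an area $O(\sqrt N\log^2N)$, the integral is $O(\log N)$. Therefore
\[
\frac12\iint\widetilde Kh=-\frac N2\widetilde G_0+O(\sqrt N\log^3N).
\]
Both expectations are thus $O(\sqrt N\log^3N)$, and $f_1=f_2$.

\begin{thebibliography}{99}
\small
\bibitem{AHM15} Y. Ameur, H. Hedenmalm, N. Makarov, Random normal matrices and Ward identities, Ann. Probab. 43 (2015).
\bibitem{AS21} S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Ann. Probab. 49 (2021).
\bibitem{BBNY19} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Adv. Theor. Math. Phys. 23 (2019); arXiv:1609.08582.
\bibitem{Ber19} R. J. Berman, Sharp deviation inequalities for the 2D Coulomb gas and quantum Hall states, I, arXiv:1906.08529.
\bibitem{Bou25} L. Bourgoin, Free energy of the Coulomb gas in the determinantal case on Riemann surfaces, arXiv:2508.20598.
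\bibitem{BL26} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{BYY26} S.-S. Byun, M. Yang, E. Yoo, Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge, arXiv:2605.29594.
\bibitem{Cha26} D. Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.
\bibitem{CT73} J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys. 34 (1973).
\bibitem{Dem} J.-P. Demailly, {\it Complex Analytic and Differential Geometry}, online book, 2012.
\bibitem{For06} P. J. Forrester, Particles in a magnetic field and plasma analogies: doubly periodic boundary conditions, J. Phys. A 39 (2006).
\bibitem{HS94} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).
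\bibitem{Hor65} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, Acta Math. 113 (1965).
\bibitem{JMP94} B. Jancovici, G. Manificat, C. Pisani, Coulomb systems seen as critical systems: finite-size effects in two dimensions, J. Stat. Phys. 76 (1994).
\bibitem{JT00} B. Jancovici, E. Trizac, Universal free energy correction for the two-dimensional one-component plasma, arXiv:cond-mat/0004137.
\bibitem{Kato50} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950).
\bibitem{Kat19} M. Katori, Two-dimensional elliptic determinantal point processes and related systems, Commun. Math. Phys. 371 (2019); arXiv:1807.08287.
\bibitem{KMMW17} S. Klevtsov, X. Ma, G. Marinescu, P. Wiegmann, Quantum Hall effect and Quillen metric, Commun. Math. Phys. 349 (2017).
\bibitem{LS17} T. Lebl\'e, S. Serfaty, Large deviation principle for empirical fields of log and Riesz gases, Invent. Math. 210 (2017).
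\bibitem{Mar88} Ph. A. Martin, Sum rules in charged fluids, Rev. Mod. Phys. 60 (1988).
\bibitem{OPS88} B. Osgood, R. Phillips, P. Sarnak, Extremals of determinants of Laplacians, J. Funct. Anal. 80 (1988).
\bibitem{RS06} H. Rosengren, M. Schlosser, Elliptic determinant evaluations and the Macdonald identities for affine root systems, Compositio Math. 142 (2006).
\bibitem{Ros26} M. Rosenzweig, Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale, arXiv:2608.24863.
\bibitem{SY25} S. Shen, J. Yu, Geometric Zabrodin--Wiegmann conjecture for integer quantum Hall states, Commun. Math. Phys. (2025).
\bibitem{ZW06} A. Zabrodin, P. Wiegmann, Large-$N$ expansion for the 2D Dyson gas, J. Phys. A 39 (2006).
\end{thebibliography}

\end{document}
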